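\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Quantization of the blow-up mass on the half-line]{Quantization of the blow-up mass and soliton resolution for the mass-critical Schr\"odinger equation with a nonlinear boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger equation on the half-line with the focusing mass-critical boundary condition $u_x+|u|^2u=0$. Equivalently, this is the cubic Schr\"odinger equation on the line with the nonlinearity concentrated at a point. We prove that every $H^1$ solution which blows up in finite time, whatever its mass, is the sum of exactly one rescaled ground state and a remainder that converges in $L^2$. In particular the concentrated mass equals the mass of the ground state. This answers, for this model, the large data blow-up question of Merle and Rapha\"el. As a consequence we obtain soliton resolution in $L^2$ for all solutions of finite variance.
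\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the initial-boundary value problem
\begin{equation}\label{eq:S}
\begin{cases}
iu_t+u_{xx}=0,\qquad x\in\R^+,\ t>0,\\
u_x(0,t)+|u(0,t)|^2u(0,t)=0,\\
u(x,0)=u_0(x),
\end{cases}
\end{equation}
with $u_0\in H^1(\R^+)$. The flow conserves the mass and the energy,
\[
M=\int_0^\infty|u|^2\,dx,\qquad E=\int_0^\infty|u_x|^2\,dx-\tfrac12|u(0,t)|^4 .
\]
The scaling $u\mapsto\lambda^{1/2}u(\lambda x,\lambda^2t)$ preserves both the equation and the mass. The solitons are $e^{i|z|^4t}S_z$, where
\[
S_z(x)=z\,e^{-|z|^2x},\qquad z\in\C\setminus\{0\}.
\]
They all have mass $\frac12$ and energy zero. The ground state is $Q=S_1=e^{-x}$.

Problem \eqref{eq:S} is equivalent to the equation with concentrated nonlinearity
\begin{equation}\label{eq:line}
i\psi_t+\psi_{xx}+\delta(x)|\psi|^2\psi=0,\qquad x\in\R .
\end{equation}
Indeed, the odd part of $\psi$ evolves freely, and the even part divided by $\sqrt2$ solves \eqref{eq:S}. Well-posedness and the existence of blow-up solutions go back to Adami and Teta \cite{AT}; see also \cite{KK1}, and \cite{AD,BO} for the half-line formulation. Holmer and Liu \cite{HL} developed the basic blow-up theory. In our normalization, they showed that solutions with $M<\frac12$ are global, that blow-up concentrates a mass of \emph{at least} $\frac12$, and that blow-up solutions with $M=\frac12$ are pseudo-conformal images of solitons. Blow-up occurs for every larger mass, for instance when $u_0=cQ$ with $c>1$. For the defocusing sign, Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV} recently proved scattering for all $L^2$ data.

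For the usual mass-critical nonlinear Schr\"odinger equation, Merle and Rapha\"el \cite{MR1,MR2,MR3} described blow-up when the mass is slightly above that of the ground state. The solution is then a modulated ground state plus a remainder converging in $L^2$. In \cite{MR3} they conjectured that a splitting into point masses and an $L^2$ remainder holds for data of any size. As far as we know, it is still open which profiles and which masses can concentrate for large data. We know of two mass-critical Schr\"odinger equations for which this has been determined: the equivariant self-dual Chern--Simons--Schr\"odinger equation \cite{KKO} and the Calogero--Moser derivative equation \cite{KiKw}. In both, the energy is a perfect square which vanishes only on solitons, so its conservation identifies the profile. For \eqref{eq:S}, as for the usual equation, the energy takes both signs and vanishes on a hypersurface.

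In this paper we answer the large data question for \eqref{eq:S}. We first fix the meaning of a solution.

\begin{definition}\label{def:sol}
A solution of \eqref{eq:S} on $[0,T)$ is a function $u\in C([0,T);H^1(\R^+))$ with $u(\cdot,0)=u_0$ such that, for every $\phi\in H^1(\R^+)$,
\begin{equation}\label{eq:weak}
i\frac{d}{dt}\int_0^\infty u\phi\,dx=\int_0^\infty u_x\phi'\,dx-f(t)\phi(0).
\end{equation}
Here and below $q(t)=u(0,t)$ and $f=|q|^2q$. We always take $T\in(0,\infty]$ to be maximal.
\end{definition}

\begin{theorem}\label{thm:main}
Let $u_0\in H^1(\R^+)$ and suppose that $T<\infty$. Then there is $u^*\in L^2(\R^+)$ such that
\begin{equation}\label{eq:main}
u(\cdot,t)-S_{q(t)}\longrightarrow u^*\quad\text{in }L^2(\R^+)\quad\text{as }t\to T .
\end{equation}
In particular $|u|^2dx\rightharpoonup\frac12\delta_0+|u^*|^2dx$ and $M=\frac12+\|u^*\|_{L^2}^2$. Moreover, as $t\to T$,
\[
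\frac{\|\partial_x(u-S_{q(t)})\|_{L^2}}{\|u_x\|_{L^2}}\to0,\qquad (T-t)\|u_x\|_{L^2}^2\to\infty .
\]
\end{theorem}

There is no restriction on the size of the data, and the limit holds along all times. Towers of bubbles and blow-up at the self-similar rate are both excluded. For \eqref{eq:line} the theorem says that every $H^1$ blow-up solution concentrates exactly the mass $2$. Global solutions are described by the next result, in which $e^{it\partial_x^2}$ is the free Neumann evolution.

\begin{theorem}\label{thm:global}
Let $u_0\in H^1(\R^+)$, $xu_0\in L^2(\R^+)$, and suppose that $T=\infty$. Then there is $u_+\in L^2(\R^+)$ such that one of the following holds as $t\to\infty$:
\begin{enumerate}
\item $\|u(\cdot,t)-e^{it\partial_x^2}u_+\|_{L^2}\to0$;
\item $\|u(\cdot,t)-e^{it\partial_x^2}u_+-S_{q(t)}\|_{L^2}\to0$ and $t|q(t)|^4\to\infty$.
\end{enumerate}
\end{theorem}

Together the two theorems give soliton resolution for all data of finite variance, with no a priori bound on the solution. As in \cite{KKO,KiKw}, the weight is needed only for global solutions. We do not determine the exact blow-up rate, and we make no claim about the usual nonlinear Schr\"odinger equation.

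Our argument has a parallel in the method of Compaan and Tzirakis \cite{CT} for the ``good'' Boussinesq equation on the half-line; see also \cite{BSZ,ET}. They extend the problem to the whole line and use the Laplace transform in time to split the boundary operator into two parts. One part oscillates in $x$ and is a free wave on the line. The other decays exponentially in $x$. In \cite{CT} this splitting is used to construct solutions. A similar splitting holds for \eqref{eq:S}. Near the blow-up time the oscillatory part disappears from the rescaled solution. The decaying part is holomorphic in time, and the boundary condition continues it to an entire function. From this we deduce that the rescaled solution approaches a soliton along a sequence of times. It then remains to exclude extra mass at scales between that of the soliton and $\sqrt{T-t}$. We show that such mass would make the soliton collapse before time $T$.

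Several ideas are borrowed. The use of a Liouville theorem for limiting solutions follows Martel and Merle \cite{MM}. Its last step, by the Titchmarsh theorem, follows Komech and Komech \cite{KK2}; see also \cite{C}. In those works the time spectrum is compact by construction or by assumption, whereas here compactness has to be proved. The truncated virial identity is due to Ogawa and Tsutsumi \cite{OT}. The virial estimate near the soliton, with its orthogonality conditions, is modeled on \cite{MR1}.

The paper is organized as follows. Section \ref{sec:not} fixes notation. Section \ref{sec:sol} introduces the boundary operator and non-radiating solutions. Section \ref{sec:est} lists the estimates we need. Theorem \ref{thm:main} is deduced from them in Section \ref{sec:main}, and Theorem \ref{thm:global} in Section \ref{sec:global}. Section \ref{sec:proofs} contains the proofs of the estimates. The Appendix justifies the representation formula and the virial identities.

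\section{Notation \& Function Spaces}\label{sec:not}

Functions on $\R^+$ are identified with their even extensions, so that $\hat u(\xi)=2\int_0^\infty\cos(x\xi)u(x)\,dx$. The operator $e^{it\partial_x^2}$ has multiplier $e^{-it\xi^2}$. For a function of time we set $\hat F(\tau)=\int e^{-it\tau}F(t)\,dt$ and $\spec F=\operatorname{supp}\hat F$.

Let $\cH$ be the space of bounded continuous functions on $\R$ with spectrum in $[0,\infty)$. These are the boundary values of bounded holomorphic functions on the upper half-plane $\C_+$ which are continuous on $\overline{\C_+}$. The extension is the Poisson integral, and we denote it by the same letter. A nonzero element of $\cH$ cannot vanish on an interval. For $g\in C_c^\infty(0,\infty)$ put
\[
\psi_g(t)=\int_0^\infty e^{it\xi^2}g(\xi)\,d\xi .
\]
This is an entire function which decreases rapidly in $\overline{\C_+}$. A tempered distribution $F$ has spectrum in $[0,\infty)$ if and only if $\int F\psi_g\,dt=0$ for all such $g$.

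Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The local mass
\[
m_\ell(t)=\int_0^\infty\chi(x/\ell)^2|u(x,t)|^2\,dx
\]
is continuous and nondecreasing in $\ell$. When $q(t)\ne0$ we define
\[
\lambda(t)=|q(t)|^{-2},\qquad w(y,t)=\frac{u(\lambda(t)y,t)}{q(t)}-Q(y),\qquad d(t)=\|w_y(\cdot,t)\|_{L^2}.
\]
Thus $w(0,t)=0$ and $d=\lambda\|\partial_x(u-S_q)\|_{L^2}$.

Unless stated otherwise, the constants implicit in $\lesssim$, $\approx$ and $O(\cdot)$ are absolute, as are $c$ and $C$. Constants written $C_u$ may depend on $M$, $E$ and $T$.

We use two classical theorems.
\begin{itemize}
\item \emph{Krein's theorem} \cite[Chapter 6]{RR}. If an entire function is a quotient of bounded holomorphic functions in each of the half-planes $\C_\pm$, then it has exponential type.
\item \emph{Titchmarsh's theorem} \cite[Theorem 4.3.3]{H}. For compactly supported distributions, the convex hull of the support of a convolution is the sum of the convex hulls of the supports.
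\end{itemize}

\section{The Boundary Operator and Non-radiating Solutions}\label{sec:sol}

We take the following local theory as known; see \cite{AT,HL}. It also follows from \cite[Theorem 1.1]{KK1} by truncating the nonlinearity.

\begin{proposition}\label{prop:lwp}
For each $u_0\in H^1(\R^+)$, problem \eqref{eq:S} has a unique maximal solution. Its mass and energy are conserved. If $T<\infty$, then $q$ is unbounded on $[0,T)$.
\end{proposition}

The even extension of $u$ solves $iu_t+u_{xx}+2f\delta=0$. Hence, for all $t,t_0\in[0,T)$,
\begin{equation}\label{eq:duh}
\hat u(\xi,t)=e^{-i(t-t_0)\xi^2}\hat u(\xi,t_0)+2i\int_{t_0}^te^{-i(t-s)\xi^2}f(s)\,ds .
\end{equation}
For $f\in C_c^\infty(\R^+)$, the Laplace transform gives the solution of the linear problem with zero initial data and $u_x(0,t)=-f(t)$ in the form
\[
\frac1\pi\int_0^\infty e^{i\omega^2t-\omega x}\hat f(\omega^2)\,d\omega+\frac i\pi\int_0^\infty e^{-i\omega^2t+i\omega x}\hat f(-\omega^2)\,d\omega .
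\]
This is the splitting described in the Introduction. The next definition describes solutions in which the second term is absent.

\begin{definition}\label{def:nr}
A non-radiating solution is a bounded, weakly continuous map $U:\R\to H^1(\R^+)$ with the following two properties. First, with $p(t)=U(0,t)$ and $F=|p|^2p$, the pair $(U,F)$ satisfies \eqref{eq:duh} for all $t,t_0\in\R$. Second,
\begin{equation}\label{eq:nr}
\sup_{h>0}\int_{-h}^h\int_{\sqrt h}^\infty|U_x|^2\,dx\,dt<\infty .
\end{equation}
\end{definition}

The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:rep}
Let $U$ be a non-radiating solution. Then $F,p\in\cH$, and
\begin{equation}\label{eq:rep}
\hat U(\xi,t)=2\int_0^\infty e^{-y\xi^2}F(t+iy)\,dy .
\end{equation}
As distributions on $\{\tau>0\}$ we have $\hat F=\sqrt\tau\,\hat p$. Moreover, for each $\zeta$ with $\Re\zeta>0$ there is a bounded holomorphic function $R_\zeta$ on $\C_+$ such that
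\begin{equation}\label{eq:abel}
p(t)=R_\zeta(t+i\zeta)+\int_0^\zeta\frac{F(t+is)}{\sqrt{\pi s}}\,ds,\qquad t\in\overline{\C_+},
\end{equation}
where the integral is taken along the segment from $0$ to $\zeta$.
\end{lemma}

\section{A Priori Estimates}\label{sec:est}

Throughout this section $u$ is a solution with $T<\infty$. All the lemmas are proved in Section \ref{sec:proofs}.

\subsection{Estimates away from the boundary}
The first lemma is a scale-invariant smoothing estimate. It controls the flow of mass between scales.

\begin{lemma}\label{lem:smooth}
\begin{enumerate}
\item If $[t_0-2h,t_0+2h]\subset[0,T)$, then
\begin{equation}\label{eq:ls}
\int_{t_0-h}^{t_0+h}\int_{\sqrt h}^\infty|u_x|^2\,dx\,dt\lesssim M+h|E| .
\end{equation}
If in addition $\ell\ge\sqrt h$ and $|t-t_0|\le h$, then
\begin{equation}\label{eq:flux}
|m_\ell(t)-m_\ell(t_0)|\le C_u\sqrt h/\ell .
\end{equation}
\item There is $u^*\in L^2(\R^+)$ such that $u(\cdot,t)\to u^*$ in $L^2(\ell,\infty)$ for every $\ell>0$. Put
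\[
m=M-\|u^*\|_{L^2}^2,\qquad m_\ell(T)=m+\int_0^\infty\chi(x/\ell)^2|u^*|^2\,dx .
\]
Then for $t\ge T/2$ and $\ell\ge\sqrt{T-t}$,
\begin{equation}\label{eq:fluxT}
|m_\ell(t)-m_\ell(T)|\le C_u\sqrt{T-t}/\ell .
\end{equation}
\end{enumerate}
\end{lemma}

The number $m$ is the concentrated mass. Our goal is to show that $m=\frac12$.

\subsection{Estimates on the boundary}
The next three lemmas are used to find a soliton along a sequence of times.

\begin{lemma}\label{lem:holder}
There is $T_1<T$ such that $q\ne0$ on $[T_1,T)$ and, for $t,t_0\in[T_1,T)$,
\begin{gather}
\lambda(t)^2\lesssim T-t,\qquad \lambda(t)^2\lesssim\lambda(t_0)^2+|t-t_0|,\label{eq:lip}\\
|q(t)-q(t_0)|\lesssim\lambda(t_0)^{-1}|t-t_0|^{1/4}\quad\text{if }|t-t_0|\le c\lambda(t_0)^2 .\label{eq:hol}
\end{gather}
\end{lemma}

\begin{lemma}\label{lem:typeI}
We have $\limsup_{t\to T}(T-t)|q(t)|^4=\infty$.
\end{lemma}

\begin{lemma}\label{lem:liouville}
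Let $U$ be a non-radiating solution such that $p(t)\ne0$ for all $t\in\R$. Then $U(x,t)=e^{i|z|^4t}S_z(x)$ with $z=p(0)$.
\end{lemma}

\subsection{Estimates near the soliton}
The following identity relates the local mass to the distance from the soliton.

\begin{lemma}\label{lem:var}
If $q(t)\neq 0$ and $\ell>0$, then
\begin{equation}\label{eq:var}
d^2+\int_0^\infty\chi(\lambda y/\ell)^2|w|^2\,dy=m_\ell-\tfrac12+\lambda^2E+O\big((1+\sqrt M)e^{-\ell/\lambda}\big).
\end{equation}
\end{lemma}

The last lemma says that a soliton cannot survive for long next to a remainder whose kinetic energy is much larger than $|E|$.

\begin{lemma}\label{lem:virial}
There is an absolute constant $\delta_0>0$ with the following property. Suppose that $q\ne0$ and $d\le\delta_0$ on an interval $I\subset[0,T)$.
\begin{enumerate}
\item There is a $C^1$ function $\tl\approx\lambda$ on $I$ with $|\frac{d}{dt}\tl^2|\lesssim d$.
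\item Suppose also that $I=[t_0-h,t_0+h]$, and that for some $\kappa>0$ we have $|E|\le\delta_0\kappa^2$ and $d\ge\kappa\lambda$ on $I$. Then $h\lesssim\lambda(t_0)/\kappa$.
\end{enumerate}
\end{lemma}

\section{Blow-up Solutions: Proof of Theorem \ref{thm:main}}\label{sec:main}

\noindent\textbf{Step 1.} \emph{There are times $t_n\to T$ with $d(t_n)\to0$.}

Take $T_n\uparrow T$, and let $t_n$ maximize $(T_n-t)|q(t)|^4$ on $[T_1,T_n]$. Put $\lambda_n=\lambda(t_n)$. By Lemma \ref{lem:typeI} the maximal value $A_n=(T_n-t_n)/\lambda_n^2$ tends to infinity. Hence $\lambda_n\to0$ and $t_n\to T$. Define
\[
u_n(x,t)=\lambda_n^{1/2}u(\lambda_nx,t_n+\lambda_n^2t),\qquad q_n(t)=u_n(0,t),\qquad |t|\le A_n/2 .
\]
Then $|q_n(0)|=1$, and $|q_n|^4\le2$ by maximality. The conservation laws give
\begin{equation}\label{eq:un}
\|u_n(\cdot,t)\|_{L^2}^2=M,\qquad \|\partial_xu_n(\cdot,t)\|_{L^2}^2=\lambda_n^2E+\tfrac12|q_n(t)|^4 .
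\end{equation}
By Lemma \ref{lem:holder} the $q_n$ are equicontinuous and $|q_n(t)|^{-4}\lesssim1+|t|$.

Pass to a subsequence so that $q_n\to p$ locally uniformly and $u_n(\cdot,0)$ converges weakly in $H^1$. The function $p$ has no real zeros. By \eqref{eq:duh} and \eqref{eq:un}, $u_n(\cdot,t)$ converges weakly in $H^1$ for every $t$. The limit $U$ is bounded in $H^1$, has boundary value $p$, and satisfies \eqref{eq:duh} with $F=|p|^2p$. In particular it is weakly continuous. For fixed $h$ and large $n$, rescaling \eqref{eq:ls} gives
\[
\int_{-h}^h\int_{\sqrt h}^\infty|\partial_xu_n|^2\,dx\,dt\lesssim M+h\lambda_n^2|E| .
\]
By weak lower semicontinuity and Fatou's lemma, $U$ satisfies \eqref{eq:nr}.

Lemma \ref{lem:liouville} now gives $U(\cdot,0)=S_z$, where $z=\lim q_n(0)$ and $|z|=1$. By \eqref{eq:un}, $\|\partial_xu_n(\cdot,0)\|_{L^2}^2\to\frac12=\|S_z'\|_{L^2}^2$. So $\partial_xu_n(\cdot,0)\to S_z'$ strongly in $L^2$, and this means $d(t_n)\to0$.

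\medskip
\noindent\textbf{Step 2.} \emph{The concentrated mass is $m=\frac12$.}

Letting $t\to T$ and then $\ell\to0$ in \eqref{eq:var} shows that $m\ge\frac12$. Suppose that $m>\frac12$. Fix $\delta\in(0,1)$ with $\frac12+2\delta<m$ and $2\delta\le\delta_0^2$. Since $M\ge m$, we can choose $\ell_n$ so that
\[
m_{\ell_n}(t_n)=\tfrac12+\delta .
\]
We claim that
\begin{equation}\label{eq:scales}
\ell_n/\lambda_n\to\infty,\qquad \ell_n\le C_u\delta^{-1}\sqrt{T-t_n}.
\end{equation}
We have $|w(y,t_n)|\le\sqrt y\,d(t_n)$. So for each fixed $L$,
\[
m_{L\lambda_n}(t_n)\to\int_0^\infty\chi(y/L)^2Q^2\,dy\le\tfrac12,
\]
which gives the first claim. The second follows from \eqref{eq:fluxT}, because $m_{\ell_n}(T)\ge m>\frac12+2\delta$.

Let $\eta\in(0,1)$ be small, depending on $\delta$ and $u$ but not on $n$. Put
\[
h_n=\eta^2\ell_n^2,\qquad I_n=[t_n-h_n,t_n+h_n].
\]
By \eqref{eq:scales}, for $\eta$ small and $n$ large we have $[t_n-2h_n,t_n+2h_n]\subset[T_1,T)$. By \eqref{eq:flux} and \eqref{eq:lip}, for $t\in I_n$ and $n$ large,
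\[
|m_{\ell_n}(t)-\tfrac12-\delta|\le C_u\eta,\qquad \lambda(t)\lesssim\eta\ell_n .
\]
Insert these bounds in \eqref{eq:var}. For $\eta$ small and $n$ large we obtain $\lambda\le\ell_n$ and
\[
\frac\delta2\le d^2+\int_0^\infty\chi(\lambda y/\ell_n)^2|w|^2\,dy\le2\delta\qquad\text{on }I_n .
\]
The upper bound gives $d\le\delta_0$. Since $|w(y)|^2\le y\,d^2$, the integral is at most $2(\ell_n/\lambda)^2d^2$. So the lower bound gives
\[
d\ge\kappa_n\lambda\quad\text{on }I_n,\qquad \kappa_n=\sqrt{\delta/6}\,\ell_n^{-1}.
\]
As $\ell_n\to0$, we have $|E|\le\delta_0\kappa_n^2$ for large $n$. Lemma \ref{lem:virial}(2) therefore applies and yields
\[
\eta^2\ell_n^2\lesssim\delta^{-1/2}\lambda_n\ell_n .
\]
This contradicts $\ell_n/\lambda_n\to\infty$. Hence $m=\frac12$.

\medskip
\noindent\textbf{Step 3.} \emph{Convergence for all times.}

Fix $\ell>0$ and let $t\to T$ in \eqref{eq:var}. Since $m=\frac12$, we get
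\[
\limsup_{t\to T}\Big(d(t)^2+\|u-S_q\|_{L^2(0,\ell)}^2\Big)\le\|u^*\|_{L^2(0,2\ell)}^2 .
\]
On $(\ell,\infty)$ we have $u\to u^*$ and $S_q\to0$ in $L^2$. Letting $\ell\to0$ proves \eqref{eq:main} and shows that $d(t)\to0$. The statement about $|u|^2dx$ follows.

Energy conservation gives $\lambda^2\|u_x\|_{L^2}^2\to\frac12$. So $d\to0$ is the asserted convergence of derivatives. Finally, Lemma \ref{lem:virial}(1) applies on an interval ending at $T$. There $\tl\to0$ and $\frac d{dt}\tl^2\to0$, so $\lambda^2=o(T-t)$. This is the last assertion. \qed

\section{Global Solutions: Proof of Theorem \ref{thm:global}}\label{sec:global}

Apply \eqref{eq:V1} below with $\varphi=\min(x,R)^2$ and let $R\to\infty$. This shows first that $\|xu\|_{L^2}$ is locally bounded, and then that it is continuous. Hence $xu\in C([0,\infty);L^2)$. The pseudo-conformal transform
\[
v(x,t)=(1-t)^{-1/2}e^{-\frac{ix^2}{4(1-t)}}\,u\Big(\frac x{1-t},\frac t{1-t}\Big),\qquad 0\le t<1,
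\]
is therefore an $H^1$ solution of \eqref{eq:S}. At each time the transformation is unitary on $L^2$. It also maps free Neumann solutions bijectively to free Neumann solutions. Write $t'=t/(1-t)$.

If $v$ extends beyond $t=1$, then $v(t)-e^{i(t-1)\partial_x^2}v(1)\to0$ in $L^2$ as $t\to1$. Transforming back gives the first alternative.

Otherwise Theorem \ref{thm:main} applies to $v$ with $T=1$. It gives
\[
v(t)-e^{i(t-1)\partial_x^2}v^*-S_{v(0,t)}\to0\ \text{ in }L^2,\qquad (1-t)|v(0,t)|^4\to\infty .
\]
Since $v(0,t)=(1+t')^{1/2}q(t')$, the second limit says that $(1+t')|q(t')|^4\to\infty$. The preimage of $S_{v(0,t)}$ is $e^{ix^2/(4(1+t'))}S_{q(t')}$. After rescaling, its squared $L^2$ distance from $S_{q(t')}$ is
\[
\int_0^\infty\Big|\exp\Big(\frac{iy^2}{4(1+t')|q(t')|^4}\Big)-1\Big|^2e^{-2y}\,dy,
\]
which tends to zero. This gives the second alternative. \qed

\section{Proofs of Estimates}\label{sec:proofs}

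\subsection{Proof of Lemma \ref{lem:smooth}: Smoothing Away from the Boundary}
Define $\Phi$ by $\Phi(0)=0$ and $\Phi'(x)=2x\chi(2x)$. Then $\Phi$ is bounded and nonnegative, $\Phi=x^2$ near zero, $\Phi''\le2$, and $\Phi'=0$ for $x\ge1$. Let $V=\int h\,\Phi(x/\sqrt h)|u|^2dx$. Then $0\le V\lesssim hM$, and \eqref{eq:V2} gives
\[
V''+8\int_{\sqrt h}^\infty|u_x|^2\,dx\le8E+CM/h .
\]
Multiply by $\chi(|t-t_0|/h)$, integrate in $t$, and move both derivatives off $V$. This proves \eqref{eq:ls}. By \eqref{eq:V1},
\begin{equation}\label{eq:mprime}
|m_\ell'(t)|\lesssim\ell^{-1}\sqrt M\,\|u_x(\cdot,t)\|_{L^2(\ell,\infty)} .
\end{equation}
Thus \eqref{eq:flux} follows from \eqref{eq:ls} and the Cauchy--Schwarz inequality.

Now let $t\ge T/2$ and $\ell\ge\sqrt{T-t}$. Divide $[t,T)$ at the points $T-2^{-k}(T-t)$, $k\geq 0$. The $k$th interval has half-length $h_k=2^{-k-2}(T-t)$, and its concentric double lies in $[0,T)$. By \eqref{eq:ls},
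\begin{equation}\label{eq:L1}
\int_t^T\|u_x(\cdot,s)\|_{L^2(\ell,\infty)}\,ds\le C_u\sum_k\sqrt{h_k}\le C_u\sqrt{T-t}.
\end{equation}
For any $\ell>0$, the function $(1-\chi(x/\ell))u$ solves the free equation with the forcing term $-2\ell^{-1}\chi'(x/\ell)u_x-\ell^{-2}\chi''(x/\ell)u$. By \eqref{eq:L1} this term belongs to $L^1((0,T);L^2)$. So $(1-\chi(x/\ell))u$ converges in $L^2$ as $t\to T$. This defines $u^*$, and $\|u^*\|_{L^2}^2\le M$. Mass conservation gives $m_\ell(t)\to m_\ell(T)$. Then \eqref{eq:fluxT} follows from \eqref{eq:mprime} and \eqref{eq:L1}. \qed

\subsection{Proof of Lemma \ref{lem:holder}: Continuity of the Boundary Values}
Let $\nu=|q(t_0)|^4+|E|$, so that $\|u_x(\cdot,t_0)\|_{L^2}^2\le\nu$. By the Cauchy--Schwarz inequality,
\[
\int|e^{-is\xi^2}-1|\,|\hat u(\xi,t_0)|\,d\xi\lesssim|s|^{1/4}\nu^{1/2}.
\]
Evaluating Duhamel's formula \eqref{eq:duh} at $x=0$ therefore gives
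\[
|q(t)-q(t_0)|\lesssim\nu^{1/2}|t-t_0|^{1/4}+\Big|\int_{t_0}^t|t-s|^{-1/2}|q(s)|^3\,ds\Big| .
\]
A continuity argument shows that, for $t\in[0,T)$ with $\nu|t-t_0|\le c$,
\begin{equation}\label{eq:boot}
|q(t)-q(t_0)|\le C\nu^{1/2}|t-t_0|^{1/4}\le\tfrac14\nu^{1/4}.
\end{equation}
Since $q$ is unbounded, this forces $\nu(T-t_0)>c$. Hence $|q(t)|\to\infty$, and we can choose $T_1$ so that $|q|^4>|E|$ on $[T_1,T)$. There $\nu\le2\lambda(t_0)^{-2}$. This gives the first bound in \eqref{eq:lip} and, after decreasing $c$, also \eqref{eq:hol}.

If $|t-t_0|\le c\lambda(t)^2$, then \eqref{eq:boot} with the two times interchanged gives $|q(t_0)|\le\frac32|q(t)|$, so $\lambda(t)\lesssim\lambda(t_0)$. Otherwise $\lambda(t)^2\lesssim|t-t_0|$. This proves the second bound in \eqref{eq:lip}. \qed

\subsection{Proof of Lemma \ref{lem:typeI}: The Self-similar Rate}
In this proof constants may depend on $u$. Suppose that $(T-t)|q(t)|^4$ is bounded. Then $|f(t)|\lesssim(T-t)^{-3/4}$, so $f\in L^1(0,T)$. By \eqref{eq:duh}, mass conservation and Fatou's lemma, the function
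\[
H(\xi)=\int_0^Te^{is\xi^2}f(s)\,ds
\]
belongs to $L^2(\R)$.

For $r>0$ let $f_r(t)=r^{3/4}f(T+rt)$ when $-T/r<t<0$, and $f_r(t)=0$ otherwise. Then $|f_r(t)|\lesssim|t|^{-3/4}$. By Lemma \ref{lem:holder}, along a sequence $r\to0$ the $f_r$ converge locally uniformly on $(-\infty,0)$ to a function $F$ with $|F(t)|\approx|t|^{-3/4}$. Set $F=0$ for $t>0$.

We have $|\int e^{it\xi^2}f_r\,dt|=r^{-1/4}|H(\xi/\sqrt r)|$. So if $g$ is supported in $[\xi_0,\infty)$ with $\xi_0>0$, then
\[
\Big|\int f_r\psi_g\,dt\Big|\le\|g\|_{L^2}\|H\|_{L^2(\xi_0/\sqrt r,\infty)}\to0 .
\]
By dominated convergence $\int F\psi_g\,dt=0$, that is, $\spec F\subset[0,\infty)$. For any $\phi\in C_c^\infty(\R)$, the convolution $F*\phi$ belongs to $\cH$ and vanishes for large $t$. Hence it vanishes identically. So $F=0$, a contradiction. \qed

\subsection{Proof of Lemma \ref{lem:liouville}: The Liouville Theorem}
By Lemma \ref{lem:rep}, $p$ and $F$ belong to $\cH$. For a function $G$ write $G^\sharp(t)=\overline{G(\bar t)}$. On the real line $\bar F=\bar p^{\,2}p$. We therefore define
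\begin{equation}\label{eq:cont}
p=F^\sharp/(p^\sharp)^2\qquad\text{in }\C_- .
\end{equation}
This function is meromorphic in $\C_-$. Since $p$ has no real zeros, it is continuous up to $\R$ and agrees there with the original $p$. By Morera's theorem $p$ is meromorphic on $\C$, and all its poles lie in $\C_-$. The formula $F=p^2p^\sharp$ continues $F$ meromorphically to $\C$. Every pole of $F$ is a pole of $p$, because $p^\sharp$ is holomorphic in $\C_-$.

\emph{The function $p$ is entire.} Suppose that $t_0\in\C_-$ is a pole of order $k\ge1$. There are only countably many poles. So we can choose $\vartheta\in(0,\pi)$ such that the ray $t(r)=t_0+re^{i\vartheta}$, $r>0$, contains none of them. Fix $L$ with $t(L)\in\C_+$, and put $\zeta=-ie^{i\vartheta}L$. Then $\Re\zeta>0$. For $r\ge L$, formula \eqref{eq:abel} reads
\[
p(t(r))=R_\zeta(t(r+L))+c_\vartheta\int_0^Ls^{-1/2}F(t(r+s))\,ds,\qquad c_\vartheta\ne0 .
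\]
Both sides are real-analytic in $r>0$, so the identity holds for all $r>0$. The first term on the right is bounded.

If $F$ is regular at $t_0$, then the integral is also bounded as $r\to0$. This is impossible, since $|p(t(r))|$ is comparable to $r^{-k}$. So $F(t(r))\sim\gamma r^{-j}$ for some $\gamma\ne0$ and some integer $j\ge1$. By dominated convergence,
\[
r^{j-1/2}\int_0^Ls^{-1/2}F(t(r+s))\,ds\to\gamma\int_0^\infty s^{-1/2}(1+s)^{-j}\,ds\ne0 .
\]
Hence $k=j-\frac12$, which is impossible for integers. So $p$ has no poles.

\emph{The function $p$ has a single frequency.} By \eqref{eq:cont} and Krein's theorem, $p$ has exponential type. It is bounded on $\R$, so its spectrum is compact by the Paley--Wiener--Schwartz theorem. Let $[\alpha,\beta]\subset[0,\infty)$ be the convex hull of $\spec p$. By Titchmarsh's theorem, the largest point in the spectrum of $F=p^2\bar p$ is $2\beta-\alpha$. On the other hand $\hat F=\sqrt\tau\,\hat p$ on $\{\tau>0\}$, so $\hat F$ vanishes on $(\beta,\infty)$. Hence $\alpha=\beta$.

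Since $p$ is bounded, $p=ze^{i\beta t}$ and $F=|z|^2p$. Formula \eqref{eq:rep} gives $\hat U=2F/(\xi^2+\beta)$. This lies in $L^2$ only if $\beta>0$, and then $U=\beta^{-1/2}Fe^{-\sqrt\beta x}$. Setting $x=0$ gives $\sqrt\beta=|z|^2$. \qed

\subsection{Proof of Lemma \ref{lem:var}: The Variational Identity}
Let $v=Q+w$. Then $v(0)=1$, $\|v\|_{L^2}^2=M$ and $\int|v_y|^2=\lambda^2E+\frac12$. Since $Q'=-Q$, an integration by parts gives
\[
d^2=\lambda^2E+1+2\Re\int v_yQ=\lambda^2E-1+2\Re\int vQ .
\]
With $\tilde\chi(y)=\chi(\lambda y/\ell)$ we also have
\[
\int\tilde\chi^2|w|^2=m_\ell-2\Re\int\tilde\chi^2vQ+\frac12-\int(1-\tilde\chi^2)Q^2 .
\]
Add the two identities, and use that $1-\tilde\chi^2$ is supported in $y\ge\ell/\lambda$. \qed

\subsection{Proof of Lemma \ref{lem:virial}: The Virial Estimate Near the Soliton}
Write
\[
\lb\phi,W\rb=\int_0^\infty\phi W\,dy,\qquad \|\phi\|^2=|\phi(0)|^2+\|\phi'\|_{L^2}^2 .
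\]
Below $W$ is always a real polynomial times $e^{-y}$. Since $|\phi(y)|\le(1+\sqrt y)\|\phi\|$, we have $|\lb\phi,W\rb|\le C_W\|\phi\|$. The operator $\Lambda=\frac12+y\partial_y$ is antisymmetric for this pairing. Put
\[
Q_1=\Lambda Q=(\tfrac12-y)e^{-y},\qquad Q_2=\Lambda Q_1=(\tfrac14-2y+y^2)e^{-y},\qquad Y=y^2e^{-y}.
\]
Direct computation gives
\begin{equation}\label{eq:table}
\begin{gathered}
\lb Q,Q_1\rb=0,\qquad \lb Q_1,Q_1\rb=-\lb Q,Q_2\rb=\tfrac18,\qquad \lb Q,\Lambda Y\rb=\tfrac14,\\
Q_1''-Q_1=2Q,\qquad Q_1(0)=\tfrac12,\qquad Q_1'(0)=-\tfrac32,\qquad Y''-Y=4Q_1 .
\end{gathered}
\end{equation}

\medsk\noindent\textbf{Modulation.} For small real $\alpha,\vartheta$ consider
\[
\eps=\eps_1+i\eps_2=e^{\alpha/2-i\vartheta}(Q+w)(e^\alpha\cdot)-Q .
\]
The map $(w,\alpha,\vartheta)\mapsto(\lb\eps_1,Q_1\rb,\lb\eps_2,Q_2\rb)$ is smooth near the origin, with $w$ measured in $\|\cdot\|$. To see this, move the dilation onto $Q_1$ and $Q_2$. By \eqref{eq:table} its Jacobian in $(\alpha,\vartheta)$ at the origin is $\frac18$ times the identity. So if $d=\|w\|\le\delta_0$, there are unique small $\alpha,\vartheta=O(d)$ such that
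\begin{equation}\label{eq:orth}
\lb\eps_1,Q_1\rb=\lb\eps_2,Q_2\rb=0 .
\end{equation}
Clearly $\|\eps\|\lesssim d$. Conversely, $\eps(0)=e^{\alpha/2-i\vartheta}-1$ gives $|\alpha|+|\vartheta|\lesssim\|\eps\|$, and hence $d\lesssim\|\eps\|$. With $\tl=e^\alpha\lambda$ and $\theta=\arg q+\vartheta$ we have
\[
u(x,t)=\tl^{-1/2}e^{i\theta}(Q+\eps)(x/\tl,t),\qquad \|\eps\|\approx d,\qquad\tl\approx\lambda .
\]
By \eqref{eq:weak}, the conditions \eqref{eq:orth} are $C^1$ equations in $(t,\tl,\theta)$. So $\tl$ and $\theta$ are $C^1$ functions of $t$.

Introduce the time $s$ by $ds=dt/\tl^2$, and set
\[
\mu=\tl_s/\tl,\qquad\gamma=\theta_s-1,\qquad a=a_1+ia_2=\eps(0),\qquad N=|1+a|^2(1+a)-1 .
\]
Then \eqref{eq:weak} becomes
\begin{equation}\label{eq:mod}
\begin{split}
\frac d{ds}\lb\eps,W\rb={}&i\big[\lb\eps,W''-W\rb+aW'(0)+NW(0)\big]\\
&-i\gamma\lb Q+\eps,W\rb-\mu\lb Q+\eps,\Lambda W\rb .
\end{split}
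\end{equation}
Take the real part with $W=Q_1$ and the imaginary part with $W=Q_2$. By \eqref{eq:table} and \eqref{eq:orth} we get $|\mu|+|\gamma|\lesssim(1+|\mu|+|\gamma|)\|\eps\|$. Hence
\begin{equation}\label{eq:par}
|\mu|+|\gamma|\lesssim\|\eps\| .
\end{equation}
Since $\frac d{dt}\tl^2=2\mu$, part (1) follows.

\medskip\noindent\textbf{The virial inequality.} Assume now the hypotheses of part (2). They imply
\begin{equation}\label{eq:hyp}
\tl^2|E|\lesssim\delta_0\|\eps\|^2,\qquad \|\eps\|\gtrsim\kappa\tl .
\end{equation}
Expanding the energy of $Q+\eps$, which equals $\tl^2E$, gives
\begin{equation}\label{eq:en}
2\lb\eps_1,Q\rb=\|\eps_y\|_{L^2}^2-3a_1^2-a_2^2-\tl^2E+O(|a|^3).
\end{equation}
In particular $\lb\eps_1,Q\rb=O(\|\eps\|^2)$.

Let $b=\lb\eps_2,Q_1\rb$, and take the imaginary part of \eqref{eq:mod} with $W=Q_1$. The terms containing $\gamma$ and $\mu$ vanish by \eqref{eq:table} and \eqref{eq:orth}. Since $\Re N=3a_1+3a_1^2+a_2^2+O(|a|^3)$, we obtain
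\[
b_s=2\lb\eps_1,Q\rb+\tfrac32a_1^2+\tfrac12a_2^2+O(|a|^3).
\]
With \eqref{eq:hyp} and \eqref{eq:en} this becomes
\begin{equation}\label{eq:bs}
b_s=\|\eps_y\|_{L^2}^2-\tfrac32a_1^2-\tfrac12a_2^2+O(\delta_0\|\eps\|^2).
\end{equation}

The quadratic form in \eqref{eq:bs} can be estimated by hand. First,
\[
a_1=\lb\eps_1,Q\rb-\lb\partial_y\eps_1,Q\rb,\qquad \|Q\|_{L^2}^2=\tfrac12 .
\]
Next let $G=(1+3y-2y^2)e^{-y}$. Then $G(0)=1$, $G'=3Q_1+2Q_2$, and
\[
\|G\|_{L^2}^2=\int_0^\infty(1+6y+5y^2-12y^3+4y^4)e^{-2y}\,dy=\tfrac74 .
\]
By \eqref{eq:orth} and an integration by parts, $a_2=-3b-\lb\partial_y\eps_2,G\rb$. Since $\frac12<\frac35$ and $\frac74<\frac95$, the Cauchy--Schwarz inequality gives
\[
a_1^2\le\tfrac35\|\partial_y\eps_1\|_{L^2}^2+C\|\eps\|^4,\qquad a_2^2\le\tfrac95\|\partial_y\eps_2\|_{L^2}^2+Cb^2 .
\]
So the form is at least $\frac1{10}\|\eps_y\|_{L^2}^2-Cb^2-C\|\eps\|^4$. The same two bounds control $|a|^2$. For $\delta_0$ small we conclude that there are absolute constants $c_0,C_0>0$ with
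\begin{equation}\label{eq:vir}
b_s\ge c_0\|\eps\|^2-C_0b^2,\qquad |b_s|\lesssim\|\eps\|^2 .
\end{equation}

\medskip\noindent\textbf{Collapse.} Take the real part of \eqref{eq:mod} with $W=Y$. By \eqref{eq:table} and \eqref{eq:par},
\[
\frac d{ds}\big(\log\tl+4\lb\eps_1,Y\rb\big)=-16b+O(\|\eps\|^2).
\]
Put $\sigma=\log\tl+4\lb\eps_1,Y\rb-C_1b$. If the absolute constant $C_1$ is large enough, then \eqref{eq:vir} gives
\[
\sigma_s\le-16b+Cb^2,\qquad |\sigma_s+16b|\le C\|\eps\|^2 .
\]
Let $K=C_0/16$, $P=e^{-K\sigma}$ and $Z=Pb$. Then $P\approx\tl^{-K}$. For $\delta_0$ small,
\[
Z_s=P(b_s-K\sigma_sb)\ge P\big(c_0-CK|b|\big)\|\eps\|^2\ge\tfrac12c_0P\|\eps\|^2 .
\]

Replacing $u$ on $I$ by $\bar u(x,2t_0-t)$ preserves the hypotheses and changes the sign of $b(t_0)$. So we may assume that $b(t_0)\ge0$. Then $Z\ge0$ and $b\ge0$ on $[t_0,t_0+h]$, and therefore $P_s=-K\sigma_sP\ge8KZ$ there. Returning to the time $t$ and using \eqref{eq:hyp}, we find
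\[
Z_t\gtrsim\kappa^2P,\qquad P_t\gtrsim P^{2/K}Z\qquad\text{on }[t_0,t_0+h].
\]
In particular $P$ is nondecreasing.

Let $P_k=2^kP(t_0)$, and let $t_k$ be the first time in $[t_0,t_0+h]$ at which $P=P_k$, if there is one. For $t\ge t_k$, integrating twice gives
\[
P(t)\ge P_k+c\kappa^2P_k^{1+2/K}(t-t_k)^2 .
\]
So within a time $C\kappa^{-1}P_k^{-1/K}$ after $t_k$, either $P$ doubles or the interval ends. Since $P$ is bounded on $I$, the second possibility occurs for some $k$. Summing over $k$,
\[
h\lesssim\kappa^{-1}P(t_0)^{-1/K}\sum_{k\ge0}2^{-k/K}\lesssim\lambda(t_0)/\kappa .
\]
This proves part (2). \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:rep}: The Representation Formula}
Fix $g\in C_c^\infty(0,\infty)$; constants may depend on $g$ and $U$. Put
\[
J(t)=\int_0^\infty e^{it\xi^2}\hat U(\xi,t)g(\xi)\,d\xi .
\]
By \eqref{eq:duh}, $J'=2iF\psi_g$. This is integrable, so the limits $J(\pm\infty)$ exist. We show that they vanish. We have $J(t)=\int_0^\infty U_x\,z\,dx$, where
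\[
z(x,t)=-2\int_0^\infty e^{it\xi^2}\sin(x\xi)\,\frac{g(\xi)}\xi\,d\xi .
\]
The $L^2_x$ norm of $z$ does not depend on $t$. If $h$ is large, $h/2\le|t|\le h$ and $x\le\sqrt h$, then one integration by parts in $\xi$ gives $|z|\lesssim h^{-1}$. For such $t$,
\[
|J(t)|^2\lesssim\|U_x(\cdot,t)\|_{L^2(\sqrt h,\infty)}^2+h^{-3/2}.
\]
Average over $h/2\le\pm t\le h$ and use \eqref{eq:nr}. This gives $J(\pm\infty)=0$.

It follows that $\int F\psi_g\,dt=0$ for all $g$, so $F\in\cH$. Rotating the contour,
\[
J(t)=-2i\int_t^\infty F\psi_g\,ds=2\int_0^\infty F(t+iy)\psi_g(t+iy)\,dy .
\]
Since $g$ is arbitrary and $\hat U$ is even, this is \eqref{eq:rep}.

Use \eqref{eq:rep} to define $\hat U(\xi,t)$ for $t\in\overline{\C_+}$ and $\xi\ne0$. For each $\xi$ this is an element of $\cH$, hence the Poisson integral of its boundary values. By Minkowski's inequality $U(\cdot,t)$ is bounded in $H^1$, and so $\hat U(\cdot,t)$ is bounded in $L^1$, uniformly on $\overline{\C_+}$. By the theorems of Fubini and Morera, $\frac1{2\pi}\int\hat U\,d\xi$ is holomorphic in $\C_+$ and is the Poisson integral of $p$. Thus $p\in\cH$.

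Let $\phi$ be a function of time with $\hat\phi\in C_c^\infty(0,\infty)$. By \eqref{eq:rep}, $\hat U(\xi,\cdot)*\phi=F*\phi_\xi$, where $\hat\phi_\xi=2\hat\phi/(\xi^2+\tau)$. Integrate in $\xi$ and use $\frac1{2\pi}\int2(\xi^2+\tau)^{-1}d\xi=\tau^{-1/2}$. This shows that $\hat p=\tau^{-1/2}\hat F$ on $\{\tau>0\}$.

Finally, by Cauchy's theorem we may deform the path in \eqref{eq:rep} so that it passes through $\zeta$. This gives
\[
\hat U(\xi,t)=e^{-\zeta\xi^2}\hat U(\xi,t+i\zeta)+2\int_0^\zeta e^{-s\xi^2}F(t+is)\,ds .
\]
Integrating in $\xi$ yields \eqref{eq:abel} with $R_\zeta(t)=\frac1{2\pi}\int e^{-\zeta\xi^2}\hat U(\xi,t)\,d\xi$. \qed

\subsection{Virial Identities}
Let $u$ be a solution, let $\varphi$ be real, bounded and Lipschitz, and put $V=\int_0^\infty\varphi|u|^2dx$. Then
\begin{equation}\label{eq:V1}
V'=2\Im\int_0^\infty\varphi'\,\bar uu_x\,dx .
\end{equation}
If moreover $\varphi$ is smooth, $\varphi=x^2$ near zero, and $\varphi'$ has compact support, then
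\begin{equation}\label{eq:V2}
V''=8E-4\int_0^\infty(2-\varphi'')|u_x|^2\,dx-\int_0^\infty\varphi''''|u|^2\,dx .
\end{equation}

To prove these at the $H^1$ level, mollify $u$ in time. The mollified function $v$ solves $iv_t+v_{xx}=0$ and is smooth in $t$ with values in $H^3(\R^+)$. The value $-v_x(0,t)$ is the mollification of $f$. With $j=2\Im(\bar vv_x)$ we have
\[
\partial_t|v|^2=-j_x,\qquad j_t=-\partial_x\big(4|v_x|^2-\partial_x^2|v|^2\big).
\]
Integrating by parts gives
\[
\frac d{dt}\int\varphi|v|^2=\int\varphi'j+\varphi(0)j(0,t)
\]
and, for the weights in \eqref{eq:V2},
\[
\frac d{dt}\int\varphi'j=4\int\varphi''|v_x|^2-\int\varphi''''|v|^2+4\Re(\bar vv_x)(0,t).
\]
As the mollification is removed, $v\to u$ in $H^1$ and $(\bar vv_x)(0,t)\to-|q(t)|^4$, both locally uniformly in time. The identities follow.

\end{document}
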